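\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newproof{proof}{Proof}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\la{\langle}
\def\ra{\rangle}
\def\ve{\varepsilon}
\def\tc{\mathrm{tc}}
\def\vol{\mathrm{vol}\,}
\def\inter{\mathrm{int}\,}
\begin{document}
\begin{frontmatter}

\title{Shortest paths on convex hypersurfaces: sweeping, Slater points, and total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We prove that the total curvature of a shortest path on a convex hypersurface in $\R^n$ is bounded by a constant depending only on $n$. For $n=3$ this is a theorem of Lebedeva and Petrunin. We also show that the best constant grows exponentially with the dimension: it lies between $\pi2^{n/2}$ and $C\sqrt n\,4^n$, where $C$ is absolute. Away from the endpoints of the path the bound does not depend on $n$. The upper estimates treat the involutes of the path as trajectories of a sweeping process with a moving halfspace, for which the minimality of the path provides Slater points.
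\end{abstract}

\end{frontmatter}

\section{Introduction and Problem Formulation}

\noindent Let $K\subset\R^n$, $n\ge2$, be a closed convex set with nonempty interior. A \emph{shortest path} on the convex hypersurface $\partial K$ is a curve $\gamma\colon[0,\ell]\to\partial K$, parametrized by arclength, of least length among the curves in $\partial K$ with the same endpoints. Its \emph{total curvature} $\tc(\gamma)$ is the supremum of the sums of exterior angles of inscribed polygonal lines. It equals $\int|\ddot\gamma|$ for a $C^2$ curve, and it is the sum of the turning angles for a path on a polyhedron; see \cite{milnor}. We study the quantity
\begin{equation}\label{theta}
\Theta_n:=\sup\big\{\tc(\gamma)\;\big|\;\gamma\mbox{ is a shortest path on a convex hypersurface in }\R^n\big\}.
\end{equation}

It is elementary that $\Theta_2=2\pi$. Estimates of $\tc(\gamma)$ that depend on the shape of $K$ go back to Liberman \cite{lib}; see also Usov \cite{usov}. Whether $\Theta_3$ is finite was asked in connection with approximate shortest paths on polytopes; see \cite{ahsv,hs,pach}. B\'ar\'any, Kuperberg and Zamfirescu \cite{bkz} gave a bound in terms of the ratio of circumradius to inradius. They also showed that $\Theta_3>2\pi$ and that a shortest path may wind around an axis any number of times. The question was answered by Lebedeva and Petrunin \cite{lp}, who proved that $\Theta_3<\infty$. Their proof uses the Gauss--Bonnet formula and is specific to surfaces. As far as we know, the finiteness of $\Theta_n$ has remained open for every $n\ge4$. We settle this problem and determine the type of growth of $\Theta_n$ by proving that
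\begin{equation}\label{main}
\pi\,2^{n/2}\le\Theta_n\le C\sqrt n\,4^n\quad\mbox{for all }\;n\ge2.
\end{equation}
Throughout the paper $C$ denotes an \emph{absolute} constant, whose value may change from line to line.

Our starting point is the work of Henrion, Jourani and Mordukhovich \cite{hjm} on sweeping processes with moving polyhedra. They show that constants of Hoffman type may blow up even for smooth data, and they control the trajectories instead by a \emph{uniform Slater condition}, that is, by points satisfying all the constraints with a definite margin. The involutes of a geodesic on $\partial K$ solve such a process with a single moving halfspace. An inscribed ball of $K$ gives a Slater point, but its margin may be arbitrarily small. Our main observation is that, for a \emph{shortest} path, the midpoint of every chord is a Slater point, except in two directions, with a margin determined by the path alone.

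The \emph{first result} obtained in this way is a \emph{dimension-free interior estimate}. The total curvature of $\gamma$ on $[\theta\ell,(1-\theta)\ell]$ is at most $C\log(1/\theta)$ (Theorem~\ref{interior}).

The \emph{second result} is the upper bound in \eqref{main} (Theorem~\ref{upper}). It requires summing the interior estimates over all scales near an endpoint. To this end we show that the mean velocity of $\gamma$ is an approximately self-contracted curve, and we apply the mean width method of Manselli and Pucci \cite{mp}; see also \cite{dddl}. The errors of this approximation are absorbed by a second use of the Slater points.

The \emph{third result} goes in the opposite direction. A self-expanding spherical curve of length $L$ generates shortest paths on convex polyhedra whose total curvature is almost $2L$ or more (Theorem~\ref{realize}). This gives the lower bound in \eqref{main}, and in particular $\Theta_3\ge2\sqrt2\,\pi$.

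The bases $4$ and $\sqrt2$ in \eqref{main} come from a volume estimate for acute cones and from an iterated zigzag. To our recollection, bounds with these bases for the length of self-contracted curves were found in unpublished work of Angel, Bubeck, Merch\'an and Nazarov. We claim no novelty for these two devices and prove what we need of them. The exact base of the exponential growth of $\Theta_n$ is not determined here.

Section~\ref{sec:slater} sets up the sweeping process and constructs the Slater points. Section~\ref{sec:int} derives the dimension-free estimates. The upper and lower bounds in \eqref{main} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, respectively.

\section{Sweeping dynamics and Slater points of shortest paths}\label{sec:slater}

\noindent In this section we reduce the problem to smooth convex bodies and explain how Slater points control curvature. We then show why inscribed balls are insufficient and construct a substitute for them.

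\subsection{\bf Truncation and smoothing}

\noindent The metric projection onto $K$ is nonexpansive and maps $\R^n\setminus\inter K$ into $\partial K$. Hence \emph{a shortest path on $\partial K$ is also shortest among the curves in $\R^n\setminus\inter K$ with the same endpoints}. This is the form in which minimality will be used.

\begin{proposition}\label{smooth}
Every shortest path on a convex hypersurface in $\R^n$ is a uniform limit of shortest paths, parametrized proportionally to arclength, on boundaries of $C^\infty$ convex bodies in $\R^n$.
\end{proposition}
\begin{proof}
Intersect $K$ with a closed ball that contains the closed $\ell$-neighborhood of $\gamma$ in its interior. The path remains shortest, so we may suppose that $K$ is compact and that $0\in\inter K$. Choose $C^\infty$ convex bodies with $K\subset K_j\subset(1+1/j)K$. The metric projections from $\partial((1+1/j)K)$ onto $\partial K_j$ and from $\partial K_j$ onto $\partial K$ are nonexpansive and move points by $o(1)$. Hence the intrinsic metrics of $\partial K_j$ converge to that of $\partial K$.

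The hypersurfaces $\partial K_j$ have nonnegative sectional curvature. Thus $\partial K$ has nonnegative curvature in the sense of Alexandrov, and its shortest paths do not branch; see \cite[Chapter~10]{bbi}. Consequently, for $0<s<t<\ell$, the arc $\gamma|_{[s,t]}$ is the only shortest path between its endpoints. By the Arzel\`a--Ascoli theorem, shortest paths on $\partial K_j$ whose endpoints tend to $\gamma(s)$ and $\gamma(t)$ converge to this arc. It remains to let $s\downarrow0$, $t\uparrow\ell$ and take a diagonal sequence. \qed
\end{proof}

By its definition, total curvature is lower semicontinuous under uniform convergence. Therefore, \emph{until the end of Section~\ref{sec:upper} we assume that $K$ is a $C^\infty$ convex body}. Write $v:=\dot\gamma$, and let $\nu(u)$ be the outer unit normal to $K$ at $\gamma(u)$. Then
\begin{equation}\label{geod}
\dot v=-\kappa\nu,\quad\kappa\ge0,\quad\la\nu,v\ra=0,\quad\la\nu(u),q-\gamma(u)\ra\le0\;\mbox{ for all }\;q\in K.
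\end{equation}
Put $d\mu:=\kappa\,du$, so that $\tc(\gamma)=\mu[0,\ell]$. With an interval $J=[s,t]\subset[0,\ell]$ of length $|J|>0$ we associate the \emph{mean}, the \emph{standard deviation} and the \emph{oscillation} of the velocity:
\begin{equation*}
\bar v(J):=\frac{\gamma(t)-\gamma(s)}{|J|},\qquad\sigma(J)^2:=\frac1{|J|}\int_J|v-\bar v(J)|^2du=1-|\bar v(J)|^2,
\end{equation*}
\begin{equation*}
D(J):=\max_{u,u'\in J}|v(u)-v(u')|.
\end{equation*}
We also set $r(J):=\sigma(J)^2/D(J)$, with $r(J):=0$ if $D(J)=0$. Note that
\begin{equation}\label{order}
r(J)\le\sigma(J)\le D(J)\le\min\{2,\mu(J)\}.
\end{equation}

\subsection{\bf Involutes as sweeping trajectories}

\noindent Consider the moving halfspace and, for $T>0$, the involute given by
\begin{equation*}
Q(u):=\big\{x\in\R^n\;\big|\;\la\nu(u),x-\gamma(u)\ra\le0\big\}\supset K,\qquad x_T(u):=\gamma(u)+(T-u)v(u).
\end{equation*}
By \eqref{geod} we have $x_T(u)\in\partial Q(u)$ and
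\begin{equation}\label{sweep}
-\dot x_T(u)=(T-u)\kappa(u)\nu(u)\in N_{Q(u)}\big(x_T(u)\big)\quad\mbox{for }\;u\le T,
\end{equation}
where $N$ is the normal cone. This is the polyhedral sweeping process of \cite{hjm} with one constraint. The \emph{margin} of a point $c\in K$ in this constraint is
\begin{equation*}
h_c(u):=\la\nu(u),\gamma(u)-c\ra\ge0.
\end{equation*}
The next lemma is the classical interior point estimate for sweeping processes (cf.\ \cite{mm}), written for \eqref{sweep}.

\begin{lemma}\label{invol}
Let $c\in K$, $[a,b]\subset[0,\ell]$, $T>b$, and $R:=|x_T(a)-c|$. Then
\begin{equation}\label{invest}
\int_a^bh_c\,d\mu\le\frac{R^2}{2(T-b)}\quad\mbox{and}\quad D[a,b]\le\frac{2R}{T-b}.
\end{equation}
\end{lemma}
\begin{proof}
It follows from \eqref{sweep} that $\frac d{du}|x_T-c|^2=-2(T-u)\kappa h_c$. This gives the first estimate and shows that $|x_T-c|\le R$ on $[a,b]$. Put $f(u):=1/(T-u)$, so that $\dot v=f\dot x_T$. For $a\le u_1<u_2\le b$, integration by parts yields
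\begin{equation*}
v(u_2)-v(u_1)=f(u_1)\big(x_T(u_2)-x_T(u_1)\big)+\int_{u_1}^{u_2}\dot f(u)\big(x_T(u_2)-x_T(u)\big)du.
\end{equation*}
Since $\dot f>0$, the right-hand side has norm at most $2Rf(u_2)\le2Rf(b)$. \qed
\end{proof}

A point with a uniformly positive margin therefore bounds the curvature. The following example shows the two obstacles to a universal bound.

\begin{example}\label{wedge}
{\rm A helix on a circular cylinder satisfies \eqref{geod} and can have any total curvature. Thus the minimality of $\gamma$ has to be used.

Next let $K:=\{x\in\R^n\,|\,|x_2|\le\ve x_1\}$, and let $\gamma$ consist of two unit segments, one on each face, that meet the edge orthogonally at the origin. This is a shortest path, and $\tc(\gamma)\to\pi$ as $\ve\downarrow0$. The margins of any $c\in K$ with respect to the two faces add up to at most $2\ve|c|$. Hence even a shortest path need not admit a useful Slater point for \emph{all} of its normals. Observe that the normals causing the trouble are almost opposite to the normals at the endpoints.}
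\end{example}

\subsection{\bf A Slater condition with two exceptional directions}

\noindent Example~\ref{wedge} suggests the following relaxation of the uniform Slater condition.

\begin{definition}\label{def}
Given unit vectors $e_0,e_1$, put $\Delta(u):=\min_{i=0,1}|\nu(u)-e_i|$. We call $c\in K$ a {\sc Slater point with modulus $\delta$ and exceptional directions $e_0,e_1$} if
\begin{equation*}
h_c(u)\ge\delta\,\Delta(u)^2\quad\mbox{for all }\;u\in[0,\ell].
\end{equation*}
\end{definition}

The next lemma is the only step in the estimates for smooth bodies that uses minimality beyond \eqref{geod}. Detours along supporting hyperplanes are familiar from the approximation algorithms in \cite{ahsv,hs}. Here they serve to bound margins from below.

\begin{lemma}\label{slater}
For every $J=[s,t]\subset[0,\ell]$, the point $c:=(\gamma(s)+\gamma(t))/2$ is a Slater point with modulus $|J|\,r(J)/48$ and exceptional directions $-\nu(s),-\nu(t)$.
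\end{lemma}
\begin{proof}
We omit the argument $J$ and write $\nu_0:=\nu(s)$, $\nu_1:=\nu(t)$. Fix $u\in[0,\ell]$ and put $m:=\nu(u)$. We may suppose that $D>0$ and $\Delta:=\min_i|m+\nu_i|>0$. It suffices to show that every number $h>h_c(u)$ satisfies
\begin{equation}\label{goal}
h\ge|J|\,r\Delta^2/48.
\end{equation}
Set $\tau:=2h/D$. If $\tau>|J|/3$, then \eqref{goal} follows from $r\le D$ and $\Delta\le2$. Suppose that $\tau\le|J|/3$, and define
\begin{equation*}
w_i:=\frac{4h(m+\nu_i)}{|m+\nu_i|^2},\quad\mbox{so that}\quad\la m,w_i\ra=\la\nu_i,w_i\ra=2h=\tau D,\quad|w_i|\le\frac{4h}\Delta.
\end{equation*}
Consider the polygonal line with vertices
\begin{equation*}
\gamma(s),\qquad y_0:=\gamma(s)+\tau\bar v+w_0,\qquad y_1:=\gamma(t)-\tau\bar v+w_1,\qquad\gamma(t).
\end{equation*}
Since $\nu_0\perp v(s)$ and $\nu_1\perp v(t)$, we have $|\la\nu_i,\bar v\ra|\le D$. Hence $\la\nu_0,y_0-\gamma(s)\ra\ge0$ and $\la\nu_1,y_1-\gamma(t)\ra\ge0$, so the first and last segments avoid $\inter K$. The margins of $\gamma(s)$ and $\gamma(t)$ in $Q(u)$ are nonnegative and add up to $2h_c(u)$. Thus every point of the chord has margin at most $2h$. It follows that $\la m,y_i-\gamma(u)\ra\ge0$ for $i=0,1$, so the middle segment avoids $\inter K$ as well.

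Traverse the three segments at constant speeds in the times $\tau$, $|J|-2\tau$, $\tau$, and call the resulting curve $\eta$. By minimality its length is at least $|J|$, whence $\int|\dot\eta|^2\ge|J|$. Its mean velocity is $\bar v$. Since $|J|-2\tau\ge\tau$, we obtain
\begin{equation*}
|J|\,\sigma^2\le\int|\dot\eta-\bar v|^2=\frac{|w_0|^2}\tau+\frac{|w_1-w_0|^2}{|J|-2\tau}+\frac{|w_1|^2}\tau\le\frac6\tau\cdot\frac{16h^2}{\Delta^2}=\frac{48hD}{\Delta^2},
\end{equation*}
which is \eqref{goal}. \qed
\end{proof}

It remains to check that the two exceptional directions do no harm. The second case in the proof below is a variant of Liberman's argument \cite{lib}.

\begin{lemma}\label{except}
Let $e_0,e_1$ be unit vectors, and let $\Delta$ be as in Definition~{\rm\ref{def}}. Then for every closed interval $I\subset[0,\ell]$ we have
\begin{equation}\label{excest}
\mu(I)\le80\,D(I)+1600\int_I\Delta^2d\mu.
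\end{equation}
\end{lemma}
\begin{proof}
Put $\beta:=|e_0+e_1|$. Suppose first that $\beta\ge1/20$, and let $e:=(e_0+e_1)/\beta$. Then $\la e_i,e\ra=\beta/2$, and so
\begin{equation*}
\la\nu,e\ra\ge\beta/2-\Delta\ge\beta/4-\Delta^2/\beta.
\end{equation*}
Since $\int_I\la\nu,e\ra\,d\mu\le D(I)$ by \eqref{geod}, integration gives \eqref{excest}.

Suppose now that $\beta<1/20$. Let $P$ be the orthogonal projector onto $e_0^\perp$, and put $X(I):=\int_I|P\nu|\,d\mu$, which is the variation of $Pv$ on $I$. Fix $e=\pm e_0$ and consider the compact set $E:=\{u\in I\,|\,\la\nu(u),e\ra\ge1/\sqrt2\}$. For $s<t$ in $E$ and $\bar v:=\bar v[s,t]$, relations \eqref{geod} give
\begin{equation*}
\la\nu(s),\bar v-v(s)\ra\le0\quad\mbox{and}\quad\la\nu(t),v(t)-\bar v\ra\le0.
\end{equation*}
As $|P\nu|\le\la\nu,e\ra$ on $E$, we deduce that
\begin{equation}\label{gap}
-\int_s^t\la\nu,e\ra\,d\mu=\la e,v(t)-v(s)\ra\le|P(\bar v-v(s))|+|P(v(t)-\bar v)|\le X[s,t].
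\end{equation}
If $E\ne\emptyset$, the integral of $\la\nu,e\ra\,d\mu$ over $[\min E,\max E]$ is at most $D(I)$. Applying \eqref{gap} to each component of $[\min E,\max E]\setminus E$ yields
\begin{equation*}
\mu(E)/\sqrt2\le\int_E\la\nu,e\ra\,d\mu\le D(I)+X(I).
\end{equation*}
Outside the two sets $E$ corresponding to $e=\pm e_0$ we have $|P\nu|\ge1/\sqrt2$. Therefore $\mu(I)\le3D(I)+5X(I)$. Finally, $|P\nu|\le\beta+\Delta\le1/10+5\Delta^2$, and hence $5X(I)\le\mu(I)/2+25\int_I\Delta^2d\mu$. This implies \eqref{excest}. \qed
\end{proof}

\section{Dimension-free estimates}\label{sec:int}

\noindent We now combine the three lemmas. The first two inequalities below are local. The third says that one curved arc controls all the curvature preceding it.

\begin{proposition}\label{local}
Let $0<8t\le\ell$ and $J:=[t,8t]$. Then
\begin{align}
D[2t,4t]&\le C\sigma(J),\label{loc1}\\
\mu[2t,4t]&\le CD(J),\label{loc2}\\
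r(J)\,\mu[a,4t]&\le CD[a,8t]^2\quad\mbox{for all }\;a\in[0,t].\label{loc3}
\end{align}
\end{proposition}
\begin{proof}
All three inequalities are trivial if $v$ is constant on $J$, so let $r(J)>0$. Take the Slater point $c$ given by Lemma~\ref{slater} for $J$, and put $T:=9t/2$ and $\bar v:=\bar v(J)$. Since $c=\gamma(t)+(T-t)\bar v$, we have
\begin{equation}\label{start}
x_T(a)-c=\int_t^a(v-\bar v)\,du+(T-a)\big(v(a)-\bar v\big).
\end{equation}
For $a\in[0,2t]$ set $B:=|x_T(a)-c|/t$. Lemma~\ref{invol} with $b=4t$ gives
\begin{equation*}
D[a,4t]\le4B\quad\mbox{and}\quad\int_a^{4t}\Delta^2d\mu\le\frac{48B^2}{7\,r(J)}.
\end{equation*}
By Lemma~\ref{except} it follows that
\begin{equation}\label{muB}
\mu[a,4t]\le C\big(B+B^2/r(J)\big).
\end{equation}

The mean of $|v-\bar v|^2$ over $[t,2t]$ is at most $7\sigma(J)^2$. We can thus choose $a\in[t,2t]$ with $|v(a)-\bar v|\le\sqrt7\,\sigma(J)$, and then \eqref{start} shows that $B\le12\sigma(J)$. This proves \eqref{loc1}. It also proves \eqref{loc2}, by \eqref{muB} and $\sigma(J)^2/r(J)=D(J)$.

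If $a\le t$, then \eqref{start} shows that $B\le6D[a,8t]$. Since $r(J)\le D[a,8t]$, inequality \eqref{loc3} follows from \eqref{muB}. \qed
\end{proof}

\begin{theorem}\label{interior}
Let $\gamma\colon[0,\ell]\to\partial K$ be a shortest path on any convex hypersurface in $\R^n$, and let $0<\theta<1/2$. Then the total curvature of $\gamma$ on $[\theta\ell,(1-\theta)\ell]$ is at most $C\log(1/\theta)$.
\end{theorem}
\begin{proof}
By Proposition~\ref{smooth} it suffices to treat smooth bodies. The interval $[\theta\ell,\ell/2]$ is covered by at most $\log_2(1/\theta)$ intervals $[2^{-k-1}\ell,2^{-k}\ell]$ with $k\ge1$. Each of them carries curvature at most $C$ by \eqref{loc2} and \eqref{order}. The other half is handled by reversing $\gamma$. \qed
\end{proof}

\section{The universal upper bound}\label{sec:upper}

\noindent The goal of this section is to remove the logarithm from Theorem~\ref{interior}. The dimension enters only through the following lemma, which adapts the mean width argument of \cite{mp}. We use the Rogers--Shephard inequality \cite{rs}: every convex body $G\subset\R^n$ satisfies $\vol(G-G)\le\binom{2n}n\vol G$. Denote
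\begin{equation*}
\Lambda_n:=9n\binom{2n}n,\qquad\alpha(s):=\Big(\frac1s\int_0^s|v(u)-v(s)|^2du\Big)^{1/2}.
\end{equation*}

\begin{lemma}\label{width}
There is a nonincreasing function $W\colon(0,\ell]\to[0,1]$ such that
\begin{equation}\label{widthest}
D[s,t/2]\le16\,\alpha(s)+4\Lambda_n\big(W(s)-W(t)\big)\quad\mbox{whenever }\;0<2s<t\le\ell.
\end{equation}
\end{lemma}
\begin{proof}
Translate $K$ so that $\gamma(0)=0$, and put $z(u):=\gamma(u)/u$ and $\sigma_u:=\sigma[0,u]$. Then $\sigma_u^2=1-|z(u)|^2$ and $\alpha(u)^2=\sigma_u^2+|v(u)-z(u)|^2$. With $\B$ the closed unit ball, define
\begin{equation*}
W(t):=\frac1{\vol\B}\int_\B\,\max_{t\le u\le\ell}\la\xi,z(u)\ra\,d\xi.
\end{equation*}
This function is nonincreasing and takes values in $[0,1]$. We claim that
\begin{equation}\label{zest}
|z(t)-z(s)|\le3\sigma_s+\Lambda_n\big(W(s)-W(t)\big)\quad\mbox{for }\;0<s<t\le\ell.
\end{equation}

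Fix $u'\in(0,\ell]$. By \eqref{geod}, the function $f(u):=|\gamma(u)-\gamma(u')|^2-u^2$ is concave. Hence the expression
\begin{equation*}
\frac{f(u)-f(0)}{uu'}+1+|z(u')|^2=|z(u)-z(u')|^2+\Big(1-\frac u{u'}\Big)\sigma_u^2
\end{equation*}
is nonincreasing in $u$. For $s\le u\le u'$ this gives $|z(u)-z(u')|^2\le|z(s)-z(u')|^2+\sigma_s^2$. In terms of $y_u:=z(u)-z(s)$, it reads
\begin{equation}\label{acute}
2\la y_u,y_{u'}\ra\ge|y_u|^2-\sigma_s^2\quad\mbox{for }\;s\le u\le u'\le\ell.
\end{equation}

To prove \eqref{zest}, we may suppose that $|y_t|>3\sigma_s$. Then \eqref{acute} yields
\begin{equation}\label{ahead}
\la y_t,y_u\ra\ge\tfrac49|y_t|^2\quad\mbox{for all }\;u\ge t.
\end{equation}
In particular $|y_u|\ge\sigma_s$ for $u\ge t$. Using \eqref{acute} again, we see that the vectors $y_u$, $u\ge t$, have pairwise nonnegative inner products. The closed convex cone $\Gamma$ they generate is therefore contained in $\Gamma^*:=\{\xi\,|\,\la\xi,y\ra\ge0\;\forall y\in\Gamma\}$.

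By Moreau's decomposition, each point of $\B$ is the difference of two orthogonal vectors, one in $\Gamma$ and one in $\Gamma^*$. Hence $\B\subset G-G$ for $G:=\Gamma^*\cap\B$. By the Rogers--Shephard inequality and $(1-1/n)^n\ge1/4$, the set
\begin{equation*}
G':=\Big(1-\frac1n\Big)G+\frac{y_t}{n|y_t|}\subset\B
\end{equation*}
has volume at least $\frac14\binom{2n}n^{-1}\vol\B$. For $\xi\in-G'$ and $u\ge t$ we get from \eqref{ahead} that
\begin{equation*}
\la\xi,z(s)\ra\ge\la\xi,z(u)\ra+\frac{4|y_t|}{9n}.
\end{equation*}
Thus $W(s)-W(t)\ge|y_t|/\Lambda_n$, which proves \eqref{zest}.

Finally, apply the second inequality in \eqref{invest} with $c=\gamma(t)$, $T=t$ and $[a,b]=[s,t/2]$. Since
\begin{equation*}
x_t(s)-\gamma(t)=(t-s)\big(v(s)-z(s)\big)+t\big(z(s)-z(t)\big),
\end{equation*}
we obtain $D[s,t/2]\le4\alpha(s)+4|z(t)-z(s)|$. Together with \eqref{zest} and $\sigma_s\le\alpha(s)$, this gives \eqref{widthest}. \qed
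\end{proof}

Summed over all dyadic scales, the error $\alpha$ in \eqref{widthest} may be as large as the quantity we wish to bound. We therefore work with windows of $M$ consecutive scales, on which \eqref{loc3} gains a factor $\sqrt M$.

\begin{theorem}\label{upper}
Every shortest path on a convex hypersurface in $\R^n$ has total curvature at most $C\sqrt n\,4^n$.
\end{theorem}
\begin{proof}
Since $\Lambda_n\le C\sqrt n\,4^n$, by Proposition~\ref{smooth} and reversal of $\gamma$ it suffices to prove that $\mu[0,\ell/2]\le C\Lambda_n$ for smooth $K$. For integers $k\le0$ put $t_k:=2^k\ell$, and define
\begin{equation*}
d_k:=D[t_k,t_{k+1}]\quad(k\le-1),\qquad J_k:=[t_k,t_{k+3}],\quad r_k:=r(J_k)\quad(k\le-3),
\end{equation*}
\begin{equation*}
S:=\sum_{k\le-1}d_k,\qquad S':=\sum_{k\le-3}r_k.
\end{equation*}
Both sums are finite, because $S'\le\sum_kD(J_k)\le3S\le3\mu[0,\ell]$. By \eqref{loc2},
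\begin{equation}\label{muS}
\mu[0,\ell/2]=\sum_{k\le-3}\mu[t_{k+1},t_{k+2}]\le CS.
\end{equation}
By \eqref{loc1} and the Cauchy--Schwarz inequality,
\begin{equation*}
S\le2+C\sum_{k\le-3}\sigma(J_k)=2+C\sum_{k\le-3}\sqrt{r_kD(J_k)}\le2+C\sqrt{SS'},
\end{equation*}
and therefore
\begin{equation}\label{SS}
S\le4+CS'.
\end{equation}

Fix an integer $M\ge1$. For $i\le-M-3$ put $A_i:=D[t_i,t_{i+M+2}]$, and let $i\le j<i+M$. The intervals $J_k$ with $i\le k<j$ lie in $[t_i,t_{j+2}]$ and cover almost every point at most three times. Hence \eqref{order} and \eqref{loc3} give
\begin{equation*}
r_j\sum_{k=i}^jr_k\le r_j^2+3r_j\,\mu[t_i,t_{j+2}]\le CA_i^2.
\end{equation*}
Summing over the $M$ values of $j$, we get $\big(\sum_{k=i}^{i+M-1}r_k\big)^2\le CMA_i^2$. Lemma~\ref{width} now yields
\begin{equation}\label{window}
\sum_{k=i}^{i+M-1}r_k\le C\sqrt M\,\Big(\alpha(t_i)+\Lambda_n\big(W(t_i)-W(t_{i+M+3})\big)\Big).
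\end{equation}

For $0<u\le t_i$, the norm $|v(u)-v(t_i)|$ is at most the sum of those $d_k$ with $k<i$ for which $u\le t_{k+1}$. Minkowski's inequality thus shows that
\begin{equation*}
\alpha(t_i)\le\sum_{k<i}2^{(k+1-i)/2}d_k,\quad\mbox{and so}\quad\sum_{i\le0}\alpha(t_i)\le4S.
\end{equation*}
Sum \eqref{window} over all $i\le-M-3$. Each $r_k$ with $k\le-M-3$ appears $M$ times on the left, and the other $M$ terms of $S'$ are at most $2$ each. The increments of $W$ add up to at most $M+3$. After division by $M$ we arrive at
\begin{equation*}
S'\le2M+\frac{CS}{\sqrt M}+C\sqrt M\,\Lambda_n,
\end{equation*}
where $C$ does not depend on $M$. Substitute this into \eqref{SS}, and take for $M$ an absolute constant so large that the coefficient of $S$ on the right is at most $1/2$. Then $S\le C\Lambda_n$, and \eqref{muS} completes the proof. \qed
\end{proof}

\section{Exponential growth in the dimension}\label{sec:lower}

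\noindent By Theorem~\ref{interior}, a shortest path of large total curvature must acquire it on many different scales near its endpoints. We construct such paths on polyhedra, prescribing one direction on each scale. Rapidly changing scales are also behind the spiralling paths of \cite{bkz}.

\begin{definition}
A regular $C^1$ curve $\zeta\colon[0,L]\to\R^n$ is {\sc strictly self-expanding} if $\la\dot\zeta(t),\zeta(t)-\zeta(s)\ra>0$ whenever $s<t$.
\end{definition}

If such a curve has unit speed, then the function
\begin{equation}\label{g}
g(s,t):=\frac{\la\dot\zeta(t),\zeta(t)-\zeta(s)\ra}{t-s},\qquad g(t,t):=1,
\end{equation}
is continuous on $\{0\le s\le t\le L\}$. Hence it has a positive lower bound $g_0$.

\begin{theorem}\label{realize}
If the unit sphere of $\R^n$ contains a strictly self-expanding curve of length $L$, then $\Theta_n\ge2L$. This remains true if only polyhedra are admitted in \eqref{theta}.
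\end{theorem}
\begin{proof}
We proceed in three steps.

\smallskip\noindent{\bf Step~1:} \emph{Directions and normals.} Let $\zeta$ be the given curve, with unit speed. For small $\rho>0$ choose $0=s_0<\dots<s_m\le L$, with $m$ maximal, so that consecutive points $c_j:=\zeta(s_j)$ are at spherical distance $2\rho$. Since $|\zeta(t)-\zeta(s)|\ge g_0|t-s|$, both the mesh and $L-s_m$ tend to zero with $\rho$. For $1\le j\le m$ define the orthonormal pair
\begin{equation*}
v_j:=\frac{c_{j-1}+c_j}{2\cos\rho},\qquad\nu_j:=\frac{c_{j-1}-c_j}{2\sin\rho}.
\end{equation*}
As $\rho\downarrow0$, we have $\nu_j=-\dot\zeta(s_{j-1})+o(1)$ uniformly in $j$, and
\begin{equation}\label{len}
\sum_{j=1}^{m-2}|v_{j+1}-v_j|=\sum_{j=1}^{m-2}\frac{|c_{j+1}-c_{j-1}|}{2\cos\rho}\to L.
\end{equation}
For $j<i-1$ it follows that $\la\nu_i,c_j-c_{i-1}\ra\ge(g_0-o(1))(s_{i-1}-s_j)$. Fix $\rho$ so small that all these numbers are positive. Since $\la\nu_i,c_{i-1}\ra=\sin\rho$, we get
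\begin{equation}\label{caps}
\la\nu_i,c_j\ra\ge\sin\rho\quad\mbox{for }\;0\le j<i\le m,
\end{equation}
with equality only for $i=j+1$. In particular, no two of the $\nu_i$ are opposite, because all of them have positive inner product with $c_0$.

Put $\lambda:=\tan\rho$. Substituting $c_j=v_j\cos\rho-\nu_j\sin\rho$ into \eqref{caps} gives
\begin{equation}\label{pos}
\la\nu_i,v_j\ra\ge\lambda\big(1+\la\nu_i,\nu_j\ra\big)>0\quad\mbox{for }\;1\le j<i\le m,
\end{equation}
where the first inequality is strict for $i>j+1$. Consequently, the vectors $w_{ij}:=v_j-\lambda(\nu_j+\nu_i)$ satisfy
\begin{equation}\label{wij}
|w_{ij}|<1\;\mbox{ for }\;i>j+1,\qquad w_{j+1,j}=v_{j+1}.
\end{equation}
The last identity follows from $c_j=v_{j+1}\cos\rho+\nu_{j+1}\sin\rho$.

\smallskip\noindent{\bf Step~2:} \emph{The polyhedron.} From now on the vectors above are fixed, and all limits refer to $\ve\downarrow0$. Let $\mathcal R$ be the reflection in the hyperplane $\Pi:=\{x\,|\,\la v_1,x\ra=-1\}$, and set
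\begin{equation*}
H_j:=\big\{x\;\big|\;\la\nu_j,x\ra\ge\ve^j\big\},
\end{equation*}
\begin{equation*}
K:=\big\{x\;\big|\;\la\nu_j,x\ra\le\ve^j\mbox{ and }\la\nu_j,\mathcal Rx\ra\le\ve^j\mbox{ for }j=1,\dots,m\big\}.
\end{equation*}
Then $\mathcal RH_1=H_1$, and $\R^n\setminus\inter K$ is the union of the halfspaces $H_j$ and $\mathcal RH_j$. Since $\mathcal R0=-2v_1$, it follows from \eqref{pos} that $0\in\inter K$. For the same reason, $q:=\ve^m\nu_m$ and $\mathcal Rq$ lie on $\partial K$ when $\ve$ is small.

By \eqref{caps}, the point $p_j:=\ve^jc_0/\sin\rho$ belongs to $H_j\cap H_m$. Passing through it, we see that
\begin{equation}\label{join}
\begin{array}{c}
\mbox{every }x\in H_j\mbox{ can be joined to }q\mbox{ in }\R^n\setminus\inter K\\
\mbox{by a path of length at most }|x|+O(\ve^j).
\end{array}
\end{equation}
Let $\gamma$ be a shortest path on $\partial K$ from $\mathcal Rq$ to $q$. Applying \eqref{join} to $-v_1+\ve\nu_1\in\Pi\cap H_1$ and reflecting, we find that $\gamma$ has length $2+O(\ve)$. Hence it stays within $o(1)$ of the segment $[-2v_1,0]$. Its last point $x_1$ on $\Pi$ equals $-v_1+o(1)$. By \eqref{pos}, the part of $\gamma$ from $x_1$ on avoids $\mathcal RH_2,\dots,\mathcal RH_m$, and $x_1\in H_1$.

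\smallskip\noindent{\bf Step~3:} \emph{The directions of $\gamma$.} We show by induction that $\gamma$ contains successive points $x_1,\dots,x_m$ such that
\begin{equation}\label{ind}
x_j\in H_j,\qquad x_j=-\ve^{j-1}\big(b_jv_j+o(1)\big)\;\mbox{ with a constant }\;b_j>0,
\end{equation}
and such that the part of $\gamma$ from $x_j$ on lies in $H_j\cup\dots\cup H_m$. Step~2 gives the case $j=1$.

Suppose that the claim holds for some $j<m$, and let $x_{j+1}$ be the last point of $\gamma$ in $H_j$. Since $q\notin H_j$, the part of $\gamma$ from $x_{j+1}$ on lies in $H_{j+1}\cup\dots\cup H_m$. Thus $x_{j+1}\in H_i$ for some $i>j$, and $y:=x_{j+1}/\ve^j$ satisfies
\begin{equation}\label{ycon}
\la\nu_j,y\ra\ge1,\qquad\la\nu_i,y\ra\ge0.
\end{equation}
By \eqref{wij} we have $\la\nu_j,v_{j+1}\ra=-\lambda(1+\la\nu_j,\nu_{j+1}\ra)<0$. Choose $b_{j+1}>0$ so that $y^*:=-b_{j+1}v_{j+1}$ satisfies $\la\nu_j,y^*\ra=1$. Then \eqref{wij} gives $|y^*|+\la v_j,y^*\ra=\lambda$.

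The point $\ve^jy^*+p_{j+1}$ lies in $H_j\cap H_{j+1}$. Going straight from $x_j$ to this point and then using \eqref{join}, we reach $q$ outside $\inter K$. By \eqref{ind}, this path has length at most $|x_j|+\ve^j(\lambda+o(1))$. On the other hand, the part of $\gamma$ from $x_j$ on has length at least
\begin{equation*}
|x_j-x_{j+1}|+|x_{j+1}|-\ve^m\ge|x_j|+\ve^j\Big(|y|-\Big\la\frac{x_j}{|x_j|},y\Big\ra\Big)-\ve^m.
\end{equation*}
Minimality therefore implies that
\begin{equation*}
|y|+\la v_j+o(1),y\ra\le\lambda+o(1).
\end{equation*}
By \eqref{pos} and \eqref{ycon} we have $-\la v_j,y\ra\le(1-\la\nu_i,v_j\ra^2)^{1/2}|y|$, so $y$ remains bounded. Every limit point of the pair $(y,i)$ satisfies \eqref{ycon} and
\begin{equation*}
\lambda\ge|y|+\la v_j,y\ra=\big(|y|+\la w_{ij},y\ra\big)+\lambda\la\nu_j+\nu_i,y\ra\ge\lambda.
\end{equation*}
Hence $\la\nu_j,y\ra=1$ and $|y|+\la w_{ij},y\ra=0$. By \eqref{wij} this forces $i=j+1$ and $y=y^*$, which completes the induction.

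According to \eqref{ind}, the direction of $x_{j+1}-x_j$ tends to $v_j$ for $j<m$. The part of $\gamma$ after its last point on $\Pi$ thus has total curvature at least $\sum_{j=1}^{m-2}|v_{j+1}-v_j|-o(1)$. The same argument, applied to the reversal of $\mathcal R\gamma$, gives this bound for the part of $\gamma$ before its first point on $\Pi$. Letting $\ve\downarrow0$ and then $\rho\downarrow0$, we conclude by \eqref{len}. \qed
\end{proof}

It remains to exhibit long self-expanding curves.

\begin{corollary}\label{lower}
We have $\Theta_n\ge\pi2^{n/2}$ for all $n\ge2$.
\end{corollary}
\begin{proof}
An arc of the unit circle of length less than $\pi$ is strictly self-expanding. By Theorem~\ref{realize} it suffices to show that one more dimension allows us to multiply the length of a strictly self-expanding spherical curve by a factor arbitrarily close to $\sqrt2$.

Let $\zeta\colon[0,L]\to\R^n$ be such a curve with unit speed. Take $k\in(0,1)$ and a periodic $C^1$ function $\phi$ with $|\dot\phi|\le k$. Put $f(t):=\ve\phi(t/\ve)$, and consider on the unit sphere of $\R^{n+1}$ the curve
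\begin{equation*}
\zeta_\ve:=\big(\sqrt{1-f^2}\,\zeta,\;f\big).
\end{equation*}
Its first component converges to $\zeta$ in $C^1$ as $\ve\downarrow0$. With $g$ from \eqref{g}, we therefore have, uniformly for $s<t$,
\begin{equation*}
\frac{\la\dot\zeta_\ve(t),\zeta_\ve(t)-\zeta_\ve(s)\ra}{t-s}\ge g(s,t)-\min\Big\{k^2,\frac{2\ve\max|\phi|}{t-s}\Big\}-o(1).
\end{equation*}
In a fixed neighborhood of the diagonal $g>(1+k^2)/2$. Outside this neighborhood $g\ge g_0$ and the minimum tends to zero. Hence $\zeta_\ve$ is strictly self-expanding for small $\ve$.

The length of $\zeta_\ve$ tends to $L$ times the mean value of $(1+\dot\phi^2)^{1/2}$. This mean is arbitrarily close to $\sqrt2$ if $k$ is close to $1$ and $\phi$ is a slightly rounded zigzag with slopes $\pm k$. \qed
\end{proof}

Theorem~\ref{upper} and Corollary~\ref{lower} together give \eqref{main}.

\end{document}
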